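# A Dehn twist of order 60 on a rational surface

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a Lagrangian sphere in the projective plane blown up at eleven points whose Dehn twist has order exactly $60$ in the symplectic mapping class group. The construction uses the variety of planes in the Fermat cubic ninefold and a count of pseudoholomorphic cubics. We also show that, for every $n\ge 11$, there is a Kähler form on $\mathbb P^2\sharp n\overline{\mathbb P}^2$ whose smoothly trivial symplectic mapping class group contains $(\mathbb Z/3)^{10}\times\mathbb Z/10$.

## 1. Introduction

A basic problem in symplectic topology is to understand the group
$$\mathcal K(X,\omega)=\ker\big[\pi_0\mathrm{Symp}(X,\omega)\to\pi_0\mathrm{Diff}(X)\big]$$
of a closed symplectic $4$-manifold. Its best known elements are the squares of Dehn twists $\tau_S$ along Lagrangian spheres. Seidel showed that $\tau_S^2$ is trivial in a few small rational surfaces and non-trivial in many other manifolds [12].

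For rational surfaces much more is now known. Evans treated the monotone blow-ups of $\mathbb P^2$ at three, four and five points [3]. J. Li, T.-J. Li and W. Wu then considered all forms with $c_1\cdot[\omega]>0$. Apart from an exceptional family of forms, they proved that the group is trivial or is described by braids on a sphere [8]. As far as we know, the order of a Dehn twist is $2$ or infinite in every closed $4$-manifold where it has been determined, and no non-trivial torsion element of $\mathcal K(X,\omega)$ has been found. This leaves the question whether a Dehn twist can have any other order and, more generally, whether $\mathcal K(X,\omega)$ can have torsion.

In this article we show that both can happen. Let $H,E_1,\dots,E_{11}$ be the usual basis of $H^2(\mathbb P^2\sharp 11\overline{\mathbb P}^2;\mathbb Z)$, and put
$$L=10H-3(E_1+\dots+E_{11}).$$
The point of this choice is that a cubic through ten of the eleven points would have area zero. We prove that the space of configurations with no such cubic has finite fundamental group, and that $L$ is ample over this space away from codimension two. We then determine the kernel of the symplectic monodromy by counting cubics in two-parameter families. Our main result is as follows.

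**Theorem 1.1.** *Let $X$ be the blow-up of $\mathbb P^2$ at eleven general points. Then $L$ is ample, and the following hold for a Kähler form $\omega$ in the class $L$.*

1. *There is a Lagrangian sphere $S\subset X$ whose Dehn twist has order exactly $60$ in $\pi_0\mathrm{Symp}(X,\omega)$.*
2. *The group $\mathcal K(X,\omega)$ contains a subgroup isomorphic to $(\mathbb Z/3)^{10}\times\mathbb Z/10$.*

Further small blow-ups give more examples in Section 6.

**Theorem 1.2.** *For every $n\ge 11$ there is a Kähler form on $\mathbb P^2\sharp n\overline{\mathbb P}^2$ for which both conclusions of Theorem 1.1 hold.*

The idea of detecting a loop of symplectic forms by counting curves of non-positive area over a spanning disk is due to Kronheimer [6]. The closest earlier work is that of Shevchishin and Smirnov [13], who used tori of square $-1$ in this way to find non-trivial symplectomorphisms of a blown-up elliptic ruled surface. Our cubics are tori of the same kind. The reduction to $\mathbb P^2$ by blowing down exceptional spheres follows the approach of Lalonde and Pinsonnault [7, 11].

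We do not determine whether the subgroup in Theorem 1.1 is all of $\mathcal K(X,\omega)$.

## 2. Symplectic monodromy

In this section we fix terminology and quote the results that we need.

**Definition.** Consider a smooth family of compact complex surfaces over a connected base $B$, with a locally constant class that is Kähler on each fiber. Choose fiberwise Kähler forms in this class. By Moser's theorem the family becomes a locally trivial symplectic fibration with some fiber $(X,\omega)$. The resulting homomorphism $\pi_1(B)\to\pi_0\mathrm{Symp}(X,\omega)$ is called the *symplectic monodromy*.

It does not depend on the chosen forms, because they form a convex set. A loop has trivial monodromy if and only if the symplectic fibration over it extends over a disk.

**Proposition 2.1** ([12]). *The Dehn twist $\tau_S$ acts on $H_2(X;\mathbb Z)$ as the reflection in $[S]$. If a proper holomorphic map from a Kähler threefold to a disk has a single critical point, and this point is non-degenerate, then its symplectic monodromy is the Dehn twist along the vanishing cycle.*

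**Proposition 2.2** ([5]). *The inclusion $PU(3)\to\mathrm{Symp}(\mathbb P^2,\omega_{FS})$ is a homotopy equivalence.*

**Proposition 2.3** ([14]). *Let $(Y,J)$ be a closed almost complex manifold. A class in $H^2(Y;\mathbb R)$ contains a symplectic form taming $J$ if and only if it is positive on every non-zero closed positive current of bidimension $(1,1)$.*

**Proposition 2.4** ([2]). *Let $C_t$ be a non-constant one-parameter family of reduced irreducible curves on a smooth projective surface. If each $C_t$ has multiplicity at least $m$ at a point $x_t$, then $C_t^2\ge m(m-1)$.*

**Proposition 2.5** ([10]). *Let $B$ be a smooth connected curve with $B^2>0$ on a simply connected smooth projective surface $\Sigma$. Then $\pi_1(\Sigma\setminus B)$ is abelian.*

We also use the standard theory of $J$-holomorphic curves in dimension four [9, 15]: Gromov compactness, generic transversality for simple curves, positivity of intersections, the adjunction formula and automatic transversality. In particular, the class of a symplectic exceptional sphere is represented by a stable $J$-holomorphic curve of genus zero for every tame $J$.

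## 3. The main construction

We begin with the space of configurations. For $v=(v_1,\dots,v_{11})\in(\mathbb C^3)^{11}$, let $\theta_k(v)$ be the determinant of the ten vectors
$$v_i^3\in\mathrm{Sym}^3\mathbb C^3\cong\mathbb C^{10},\qquad i\ne k.$$
Its zero set $\Theta_k\subset(\mathbb P^2)^{11}$ consists of the configurations $p=(p_1,\dots,p_{11})$ for which the ten points $p_i$, $i\neq k$, lie on a cubic.

Ten points on a smooth cubic form an irreducible family of dimension $19$, while ten points on a singular cubic depend on at most $18$ parameters. Hence $\Theta_k$ is irreducible. The equation $\theta_k$ is reduced, since for nine general points it is the equation of a smooth cubic in the tenth. Put
$$U=(\mathbb P^2)^{11}\setminus(\Theta_1\cup\dots\cup\Theta_{11}).$$
The points of a configuration in $U$ are distinct. Let $e_k\in H_1(U;\mathbb Z)$ be the class of a meridian of $\Theta_k$, and let $s=e_1+\dots+e_{11}$.

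**Lemma 3.1.** *The group $H_1(U;\mathbb Z)$ is generated by $e_1,\dots,e_{11}$, subject only to the relations $3(s-e_i)=0$. Its order is $10\cdot3^{11}$. The loops in a $PGL_3(\mathbb C)$-orbit give the subgroup generated by $10s$, and*
$$A:=H_1(U;\mathbb Z)/\langle 10s\rangle\cong(\mathbb Z/3)^{10}\times\mathbb Z/10 .$$
*The element $s-e_1-e_2$ has order $30$ in $A$.*

*Proof.* Every loop in $U$ bounds a disk $D$ in $(\mathbb P^2)^{11}$, and its class is $\sum_k(D\cdot\Theta_k)e_k$. The relations come from the intersection numbers of the $\Theta_k$ with $H_2((\mathbb P^2)^{11};\mathbb Z)$. A line in the $i$-th factor gives $3(s-e_i)$, and these eleven vectors have determinant $\pm10\cdot3^{11}$.

For a loop that lifts to $(\mathbb C^3\setminus0)^{11}$, the coefficient of $e_k$ may be taken to be the winding number of $\theta_k$. We have $\theta_k(gv)=(\det g)^{10}\theta_k(v)$. Thus the generator $\mathrm{diag}(e^{2\pi it},1,1)$ of $\pi_1(PGL_3(\mathbb C))$ gives $10s$.

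In $A$ we have $30e_i=30s=0$. The $3$-primary part is therefore $(\mathbb Z/3)^{11}/\langle s\rangle$. In the part prime to $3$ every $e_i$ equals $s$, and $e_i\mapsto1$ identifies this part with $\mathbb Z/10$. The element $s-e_1-e_2$ is non-zero in the first part and equals $9$ in the second, so its order is $30$. $\square$

### Main Construction

Next we construct a finite cover of $U$. Let
$$V=\{v\in(\mathbb C^3)^{11}:\ v_1^3+\dots+v_{11}^3=0\}.$$
This is a cone in $\mathbb C^{33}$ defined by ten cubic equations. Its points of rank three are the parametrized planes in the Fermat cubic in $\mathbb P^{10}$. On $V$ the functions $\theta_k$ agree up to sign. We write $\theta=\theta_{11}$, which has degree $30$, and put $V^\circ=V\cap\{\theta\ne0\}$.

For a configuration in $U$, the cubes of any representing vectors satisfy a unique linear relation, and none of its coefficients vanishes. Taking cube roots of these coefficients, we see that
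$$\mathbb P(V^\circ)\longrightarrow U \tag{1}$$
is an unramified covering of degree $3^{10}$.

**Lemma 3.2.** *There is a closed subcone of $V$ of dimension at most $20$ outside which the ten equations of $V$ have independent differentials and $\theta=0$ defines a smooth reduced divisor in $V$.*

*Proof.* The equations of $V$ are $\sum_kG(v_k)=0$, where $G$ runs over the cubic forms. Their differentials are dependent at $v$ exactly when some $G\ne0$ has $dG(v_k)=0$ for all $k$. This does not happen on $V^\circ$.

Suppose first that some $v_k$ is zero. The other ten vectors satisfy the same ten equations. Where the differentials of these equations are independent, the solutions have dimension $20$. Elsewhere the ten vectors lie over the singular locus of a cubic, hence in three lines or in one plane of $\mathbb C^3$. The first case has dimension at most $6+10$. In the second case, coordinates $x,y$ on the plane give two independent conditions $\sum x_k^3=\sum y_k^3=0$, so the dimension is at most $2+18$.

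Now assume that all $v_k$ are non-zero, and let $r$ be the number of conditions that the points $p_k=[v_k]$ impose on cubics. Over a $d$-dimensional family of such configurations, $V$ has dimension at most $d+11-r$.

*The case $r\le8$.* Let $\Gamma$ be the fixed part of the system of cubics through the points, and let $e\in\{0,1,2\}$ be its degree. Suppose that $j$ of the points lie off $\Gamma$ and that they impose $r'\le j$ conditions on curves of degree $3-e$. These $j$ points lie in the finite base locus determined by $r'$ of them. For $e=0,1,2$ respectively, $\Gamma$ depends on $a=0,2,5$ parameters, and $r=r'+b$ with $b=0,4,7$. Hence
$$d+11-r\le a+(11-j)+2r'+11-r'-b=22+a-b-(j-r').$$
This is at most $20$ for $e=1,2$. For $e=0$ we have $j=11$ and $r'\le 8$, so it is at most $19$.

*The case $r=9$.* Let $F$ be the unique cubic through the points, and let $\sum c_kv_k^3=0$ be a non-zero relation with $c_{11}=0$. Up to a non-zero factor,
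$$d\theta(\xi)=\sum_kc_k\,dF(v_k)(\xi_k).$$
A dependence between $d\theta$ and the differentials of the equations is a pair $(t,G)\ne0$ with $tc_k\,dF(v_k)=dG(v_k)$ for all $k$. By Euler's formula $G$ vanishes at the points, so $G=\lambda F$. Then $(tc_k-\lambda)_k$ is a non-zero relation among the $v_k^3$, and it involves only singular points of $F$.

If $F$ is reduced, it has at most three singular points, and these impose independent conditions on cubics. So two of the $p_k$ coincide at a singular point of $F$, and $d\le8+9$. If $F$ is not reduced, then $d\le4+11$. In both cases $d+11-r\le19$. $\square$

**Theorem 3.1.** *The group $\pi_1(U)$ is abelian of order $10\cdot3^{11}$.*

*Proof.* Every component of $V$ has dimension at least $23$. By Lemma 3.2, $\mathbb P(V)\subset\mathbb P^{32}$ is a complete intersection of dimension $22$, and a general linear subspace of codimension $20$ misses the excluded locus. By Bertini's theorem this subspace cuts out a smooth complete intersection surface $\Sigma$, on which $\theta=0$ is a smooth connected curve $B\in|\mathcal O_\Sigma(30)|$.

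The surface $\Sigma$ is simply connected and its hyperplane class is primitive. Proposition 2.5 therefore gives
$$\pi_1(\Sigma\setminus B)=H_1(\Sigma\setminus B;\mathbb Z)=\mathbb Z/30.$$
Since $\Sigma\setminus B$ is connected and meets every component of $\mathbb P(V^\circ)$, the latter is connected. By the Lefschetz theorem for smooth quasi-projective varieties [4], $\pi_1(\Sigma\setminus B)$ surjects onto $\pi_1(\mathbb P(V^\circ))$.

The covering (1) now shows that $|\pi_1(U)|\le30\cdot3^{10}$. By Lemma 3.1 this is already the order of the abelianization of $\pi_1(U)$. $\square$

## 4. Existence of Kähler forms

In this section we prove that $L$ is ample over a sufficiently large part of $U$. For general points, ample classes of this kind were studied by Xu [16] and Biran [1]. We need a statement in codimension one, and we obtain it by the moving point method of [2, 16].

We allow $p_2$ to be infinitely near to $p_1$. Thus let $P$ be the $22$-dimensional space of configurations in which $p_2$ is any point of the blow-up of $\mathbb P^2$ at $p_1$, and $p_3,\dots,p_{11}$ are distinct points away from the images of $p_1,p_2$. Let $\Delta\subset P$ be the divisor where $p_2$ lies on the exceptional curve. For $p\in P$ we denote by $X_p$ the successive blow-up, by $E_i$ the total transforms of the exceptional curves, and by $K$ the canonical class. Note that
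$$L=H-3K,\qquad L^2=1.$$

**Lemma 4.1.** *Let $Z$ be either an irreducible divisor in $U$ or the divisor $\Delta$, and let $p\in Z$ be very general. Then $L\cdot C>0$ for every irreducible curve $C\subset X_p$, except for the $(-2)$-curve $E_1-E_2$ when $Z=\Delta$.*

*Proof.* This is clear for curves contracted in $\mathbb P^2$. Suppose that $C$ has class $dH-\sum m_iE_i$ with $d\ge1$, and that
$$\delta:=-L\cdot C=3\sum m_i-10d\ge0.$$
Since $p$ is very general, $C$ deforms along $Z$.

Assume first that $m_j\ge2$ for some $j\ge3$. As $Z$ is a divisor, we can move $p_j$ within $Z$ while fixing the other ten points. Proposition 2.4, applied on the blow-up at those ten points, gives
$$-C^2\le m_j. \tag{2}$$
On the other hand,
$$-C^2=\sum_i\Big(m_i-\frac{3d}{10}\Big)^2+\frac{d^2}{100}+\frac{d\delta}{5},\qquad m_j-\Big(m_j-\frac{3d}{10}\Big)^2\le\frac{3d}{10}+\frac14 .$$
Hence $d^2/100+d\delta/5\le3d/10+1/4$. The image of $C$ in $\mathbb P^2$ is singular, so $d\ge3$, and it follows that $\delta\le1$.

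Put $k=K\cdot C$ and $n_i=k-m_i$. A direct computation gives
$$d=3k-\delta,\qquad \sum n_i=k+3\delta,\qquad -C^2=\sum n_i^2-\delta^2 .$$
So (2) becomes
$$\delta(3-\delta)+n_j^2+\sum_{i\ne j}n_i(n_i-1)\le0.$$
This forces $\delta=0$, $n_j=0$ and $n_i\in\{0,1\}$ for all $i$. Thus $k=m_j\ge2$, and exactly $k$ of the $m_i$ equal $k-1$. If $k\ge3$, some $i\ge3$ has $m_i=k-1\ge2$. The same argument with $i$ in place of $j$ then gives $n_i=0$, which is absurd. Hence $k=2$, and $C$ is a sextic with nine of the points as double points and the other two as simple points.

Assume next that $m_j\le1$ for all $j\ge3$. If $d\ge2$, then $m_1+m_2\le d$. So $10d\le3(d+9)$ and $d\le3$.

No cubic passes through ten of the points. For $Z\subset U$ this is the definition of $U$, and for $Z=\Delta$ it holds because $p_3,\dots,p_{11}$ are general. The remaining possibilities are listed below, with upper bounds for the number of parameters.

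| Image of $C$ in $\mathbb P^2$ | Curve | Points |
|---|---|---|
| line through at least $4$ points | $2$ | $4+14$ |
| conic through at least $7$ points | $5$ | $7+8$ |
| cubic, double at one point and through at least $8$ others | $8$ | $8+4$ |
| sextic, double at $9$ points and through the other $2$ | $18$ | $2$ |

The last row uses the fact that irreducible plane curves of degree $d$ and geometric genus $g$ depend on $3d+g-1$ parameters, here with $g\le1$. Each total is $20$. Since $\dim Z=21$, none of these curves exists. $\square$

Let $U^\circ\subset U$ be the Zariski open set over which $L$ is ample. By Lemma 4.1 and the Nakai–Moishezon criterion, its complement contains no divisor. Hence $\pi_1(U^\circ)=\pi_1(U)$.

The family $X_p$ is trivial along a $PGL_3(\mathbb C)$-orbit. By Lemma 3.1 and Theorem 3.1, the symplectic monodromy over $U^\circ$ therefore factors through $A$. The family extends smoothly over the space of all ordered configurations of distinct points, which is simply connected. So the monodromy is smoothly trivial, and we obtain a homomorphism
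$$\mu:A\longrightarrow\mathcal K(X,\omega).$$

**Proposition 4.1.** *There is a Lagrangian sphere $S\subset X$ with $\tau_S^2=\mu(s-e_1-e_2)$.*

*Proof.* Take a very general $p\in\Delta$. Choose affine coordinates $x,y$ in which $p_1$ is the origin and $p_2$ is the direction of the $x$-axis. Over a small disk with coordinate $u$, blow up the constant family $\mathbb P^2$ along the smooth curve $\{y=0,\ x^2=u\}$ and along the constant sections $p_3,\dots,p_{11}$.

The total space is smooth. The projection has one critical point, which lies in the chart $u=x^2-yw$ and is non-degenerate. The central fiber is $X_p$ with the $(-2)$-curve contracted. The class $L$ comes from a line bundle on the total space, which is ample on the central fiber by Lemma 4.1. After shrinking the disk it is relatively ample. By Proposition 2.1 the monodromy is a Dehn twist $\tau_S$.

Putting $u=t^2$, we see that $\tau_S^2$ is the monodromy of the loop $p_1=(t,0)$, $p_2=(-t,0)$, where $t$ runs over a small circle. The functions $\theta_1$ and $\theta_2$ do not vanish at $t=0$. For $k\ge3$, the function $\theta_k$ has a simple zero there, because no cubic passes through the tangent vector $(p_1,p_2)$ and eight general points. So the loop has class $e_3+\dots+e_{11}$. $\square$

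## 5. Properties of the monodromy

In this section we prove that $\mu$ is injective. We start with a count of cubics in $\mathbb P^2$. Let $J_0$ be the standard complex structure and let $D$ be the closed unit disk.

**Definition.** Let $J$ be an almost complex structure on $\mathbb P^2$ tamed by $\omega_{FS}$, and let $p$ be a configuration of eleven distinct points. The pair $(J,p)$ is called *good* if no $J$-holomorphic curve of degree at most three, reducible or not, contains ten of the points.

This is an open condition by Gromov compactness. The pair $(J_0,p)$ is good exactly when $p\in U$.

**Lemma 5.1.** *Let $(J_z,p(z))$, $z\in D$, be a smooth family of good pairs with $J_z=J_0$ on $\partial D$. Then the loop $p|_{\partial D}$ is zero in $H_1(U;\mathbb Z)$.*

*Proof.* It suffices to show that the disk $p$ has intersection number zero with each $\Theta_k$. Perturb $p$ slightly in the interior of $D$, so that it is transverse to $\Theta_k$ and the ten points $p_i(z)$, $i\ne k$, never lie on a singular cubic for $J_0$. This is possible because such configurations have complex codimension at least two.

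The space of tame almost complex structures is contractible. Hence we may choose a family $J_{z,t}$ over $D\times[0,1]$ which equals $J_z$ for $t=0$, equals $J_0$ for $t=1$ and for $z\in\partial D$, and is generic in the interior. Let $\mathcal M$ be the space of triples $(z,t,C)$, where $C$ is a simple $J_{z,t}$-holomorphic curve of genus one and degree three through the points $p_i(z)$, $i\ne k$. Without point constraints such curves have real index $18$. So $\mathcal M$ is an oriented manifold of dimension $18-20+3=1$.

We claim that $\mathcal M$ is compact. Consider a Gromov limit, and the simple curves underlying its non-constant components. By adjunction, either there is one embedded curve of genus one and degree three, or all of them are rational.

In the second case their degrees $d_j$ satisfy $\sum d_j\le3$, so their total index is $\sum(6d_j-2)\le16$. Since $16-20+3<0$, such curves do not pass through the ten points over the interior of $D\times[0,1]$. They do not occur over the boundary either, by goodness and by the choice of $p$.

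In the first case, any other components form trees of constant spheres. Such a tree would carry at least two marked points, which is impossible because the $p_i(z)$ are distinct. This proves the claim.

The boundary of $\mathcal M$ lies entirely over $t=1$. There it consists of the smooth complex cubics through the ten points. These curves are regular, and the evaluation map identifies the space of smooth cubics with ten distinct marked points holomorphically with an open subset of the determinantal hypersurface. So the signed number of boundary points is, up to an overall sign, the intersection number of $p$ with $\Theta_k$. This number is therefore zero. $\square$

The next two lemmas allow us to pass from a blow-up to $\mathbb P^2$. The first is a case of Pinsonnault's result on exceptional classes of minimal area [11], and we include a short proof.

**Lemma 5.2.** *Let $X$ be a blow-up of $\mathbb P^2$ with a Kähler form $\omega$ in the class $N-cK$, where $N$ is nef and $c>0$. Let $E$ be an exceptional curve with $N\cdot E=0$. Then, for every $\omega$-tame $J$, the class of $E$ is represented by a unique embedded $J$-holomorphic sphere, and this sphere depends smoothly on $J$.*

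*Proof.* The class is represented by a stable curve of genus zero and area $c$. Since $K\cdot E=-1$, the simple curve $C$ underlying some component has $K\cdot C\le-1$. By adjunction, $C^2\ge-1$.

If $C^2\ge0$, then $C$ and $N$ lie in the closure of the same half of the positive cone, so $N\cdot C\ge0$. If $C^2=-1$, then $C$ is an exceptional sphere. Its class is then effective for the complex structure of $X$, and again $N\cdot C\ge0$.

Thus $C$ has area at least $c$, so it is the whole stable curve. It is embedded by adjunction and unique by positivity of intersections. Automatic transversality gives the smooth dependence. $\square$

**Lemma 5.3.** *Let $(X_z,\omega_z)$, $z\in D$, be a symplectic fibration with fiberwise tame almost complex structures $J_z$. Suppose that over $\partial D$ it is a family of complex blow-ups of $\mathbb P^2$ at distinct points, and that some of the exceptional curves extend to smooth families of disjoint embedded $J_z$-holomorphic spheres.*

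*Then we can change $J_z$ over the interior of $D$, keeping it $\omega_z$-tame, so that these spheres are contracted by a smooth family of pseudoholomorphic maps $\pi_z:(X_z,J_z)\to(Y_z,J'_z)$. Near the spheres, $\pi_z$ is an ordinary complex blow-down. Moreover, $J'_z$ is tamed by a smooth family of symplectic forms in the class $\pi_{z*}[\omega_z]$, which may be prescribed over $\partial D$.*

*Proof.* Over $\partial D$, affine charts of $\mathbb P^2$ identify a neighborhood of each sphere holomorphically with a neighborhood of the zero section of its normal bundle. Extend the holomorphic structure of the complex normal bundle over $D$. Extend the tubular neighborhood as well, keeping its derivative along the zero section $J_z$-linear. Both choices are made in contractible spaces.

This gives an integrable structure near the spheres, modelled on $\mathcal O_{\mathbb P^1}(-1)$. It agrees with $J_z$ at the points of the spheres, so it is $\omega_z$-tame nearby. We join it to $J_z$ through tame structures, making no change over $\partial D$. We can now contract the spheres.

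Let $T$ be a non-zero closed positive current of bidimension $(1,1)$ on $Y_z$. Near each contracted point, $T=dd^c\varphi$ for a plurisubharmonic function $\varphi$. Hence $\pi_z^*T$ is a non-zero closed positive current in the class $\pi_z^*[T]$, and
$$\pi_{z*}[\omega_z]\cdot[T]=[\omega_z]\cdot[\pi_z^*T]>0.$$
Proposition 2.3 gives a taming form in the required class for each $z$. Taming is an open and convex condition, so a partition of unity on $D$ gives the family. $\square$

**Proposition 5.1.** *The homomorphism $\mu:A\to\mathcal K(X,\omega)$ is injective.*

*Proof.* Let $\gamma$ be a loop in $U^\circ$ with trivial symplectic monodromy. The family over $\gamma$ extends to a symplectic fibration $(X_z,\omega_z)$ over $D$, with $[\omega_z]=L$. Extend the complex structures to tame almost complex structures $J_z$.

Since $L=H-3K$, Lemma 5.2 applies to all eleven classes $E_i$. The resulting spheres are disjoint by positivity of intersections. Contract them by Lemma 5.3. We obtain a symplectic fibration with fiber $\mathbb P^2$, together with tame structures $J'_z$ and eleven disjoint sections. Over $\partial D$ we take the form to be a multiple of $\omega_{FS}$.

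Suppose that a $J'_z$-holomorphic curve of degree $d\le3$ contains ten of the marked points. Its proper transform has $\omega_z$-area at most
$$10d-3\cdot10\le0,$$
which is impossible. Therefore a symplectic trivialization over $D$ turns our data into a disk of good pairs.

Over $\partial D$ this trivialization differs from the given one by a loop in $\mathrm{Symp}(\mathbb P^2,\omega_{FS})$. By Proposition 2.2, that loop is homotopic to a loop $g$ in $PU(3)$. Symplectomorphisms preserve goodness, so the loop $(J_0,g\gamma)$ bounds a disk of good pairs.

By Lemma 5.1, $g\gamma$ is zero in $H_1(U;\mathbb Z)$. By Lemma 3.1 the class of $\gamma$ is a multiple of $10s$, so it is zero in $A$. $\square$

*Proof of Theorem 1.1.* Ampleness was proved in Section 4. Part (2) follows from Lemma 3.1 and Proposition 5.1. Together with Proposition 4.1, they also show that $\tau_S^2$ has order $30$. The odd powers of $\tau_S$ act non-trivially on homology, so $\tau_S$ has order $60$. $\square$

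## 6. More examples

In this section we add further small blow-ups.

*Proof of Theorem 1.2.* Let $n>11$, and let $U_n$ be the space of configurations of $n$ distinct points whose first eleven form a configuration in $U^\circ$. The projection $U_n\to U^\circ$ is a fiber bundle with simply connected fiber. Hence $\pi_1(U_n)=\pi_1(U)$.

Choose a finite $2$-complex $W\subset U_n$ such that $\pi_1(W)\to\pi_1(U_n)$ is an isomorphism. We may assume that $W$ contains the orbit loop of Lemma 3.1, and the loop of Proposition 4.1 with $n-11$ constant points added. By compactness, for a sufficiently small rational $\varepsilon>0$ the class
$$L_\varepsilon=L-\varepsilon(E_{12}+\dots+E_n)$$
is ample over $W$ and relatively ample on the nodal degeneration. As before, the monodromy gives a homomorphism $\mu_n:A\to\mathcal K(X,\omega)$ for the $n$-fold blow-up, and $\mu_n(s-e_1-e_2)$ is the square of a Dehn twist.

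It remains to prove that $\mu_n$ is injective. With $K$ now denoting the canonical class of the $n$-fold blow-up, we have
$$L_\varepsilon=N-\varepsilon K,\qquad N=\Big(1-\frac\varepsilon3\Big)L+\frac\varepsilon3H.$$
The class $N$ is nef and vanishes on $E_{12},\dots,E_n$.

Suppose that $\mu_n(\gamma)=1$, and extend the family over $D$. By Lemmas 5.2 and 5.3 we can contract the last $n-11$ exceptional spheres over the whole disk. The result is a symplectic fibration in the class $L$ which extends the Kähler family of eleven-point blow-ups over $\gamma$. Thus $\mu(\gamma)=1$, and $\gamma$ is zero in $A$ by Proposition 5.1. $\square$

**Remarks.** 1. The family of Section 4 descends to the unordered configuration space $U^\circ/\mathfrak S_{11}$. Its symplectic monodromy group is an extension of $\mathfrak S_{11}$ by $A$. So $\tau_S$ lies in a finite subgroup of $\pi_0\mathrm{Symp}(X,\omega)$ of order $11!\cdot590490$.

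2. With ten points in place of eleven, the computation of Lemma 3.1 gives $\mathbb Z/3$, generated by the orbit loop. In that case the count of cubics detects nothing.

**Open Problem.** For $(X,\omega)$ as in Theorem 1.1, is $\mu:A\to\mathcal K(X,\omega)$ surjective?
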